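# Relative vanishing for cuspidal sheaves on Shimura varieties in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be the map from a toroidal to the minimal compactification of an integral model of a Shimura variety, and let $D$ be the boundary. Stroh proved that $R^q\pi_*\mathcal O(-D)=0$ for $q>0$ on smooth models whose residue characteristic $p$ is at least the dimension. We remove the bound on $p$ for every Shimura datum, under a mild condition on the level away from $p$, and we allow automorphic coefficients of all weights. We also prove the vanishing in abelian type, for every $p$ and every level at $p$. Both results follow from a criterion involving only the Hecke correspondences at one auxiliary prime and the incidence of boundary strata.

## 1. Introduction

### 1.1. Known results

Stroh [St] proved $R^q\pi_*\mathcal O(-D)=0$ for $q>0$, for any Shimura variety of dimension $d\le p$. He assumes a smooth model with normal crossings boundary, with $-D$ relatively ample and with log canonical bundle pulled back from the minimal compactification. The Siegel case was known for all $p$ [AIP]. The best later results that I know are the following.

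* Lan and Stroh [LS1] treated automorphic bundles in PEL type, for $p$ larger than an explicit bound.
* Lan [L1], [L2, Thm. 8.6] proved the vanishing in PEL type for all $p$, including bad reduction, and deduced a higher Koecher principle.
* Lan and Stroh [LS2] extended this to well-positioned subschemes, in a framework of PEL and Hodge type models. In [GK] the vanishing is a hypothesis for general Hodge type.
* Boxer and Pilloni [BP, §4.1] proved it beyond PEL type in characteristic zero.

The proofs that work for small $p$ use integral boundary charts built from degenerating abelian varieties. Integral compactifications in abelian type were constructed recently [W1, W2, MW]. I know of no vanishing theorem for them valid for all $p$, and none for a general Shimura datum with $p<d$.

### 1.2. Setting

Let $R$ be a complete discrete valuation ring with residue field $k=\overline{\mathbb F}_p$ and fraction field $F$ of characteristic zero. Fix a Shimura datum with group $G$, and compatible embeddings of its reflex field into $F$ and of $F$ into $\mathbb C$. Fix a prime $\ell\neq p$ and a neat level $K=K^\ell K_\ell$.

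Let $S$ be the Shimura variety over $F$, of dimension $d$, and let $S^*$ be its minimal compactification. Let $\bar S$ be a compactification over $F$ whose complex components are toroidal in the sense of [AMRT].

A **model** is a morphism $\pi:\bar X\to X^*$ of normal proper flat $R$-schemes with generic fibre $\bar S\to S^*$, subject to two conditions. Write $D$ for the reduced closure of $\bar S\setminus S$ and put $X=\bar X\setminus D$. We require that

* $\pi|_X$ is an open immersion;
* there is an effective Cartier divisor $A$ with support $D$ such that $-A$ is $\pi$-ample.

For an open subgroup $U\subset K_\ell$, let $S_U$ be the Shimura variety of level $K^\ell U$. Let $X_U,\bar X_U,X_U^*$ be the normalizations of $X,\bar X,X^*$ in $S_U$. By going-down, $\bar X_U\to X_U^*$ is again a model.

For $g\in G(\mathbb Q_\ell)$, a subscript $g$ denotes the level $U=K_\ell\cap gK_\ell g^{-1}$. Let $p_1:S_g\to S$ be the projection and $p_2:S_g\to S$ right translation by $g$. Let $\bar X_i$ be the normalization of $\bar X$ in $S_g$ via $p_i$. Thus $p_2$ is a morphism on $\bar X_2$ and a rational map on $\bar X_1$.

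A coherent sheaf $\mathcal F$ on $\bar X$ is **Hecke-invariant** if, for every $g$, we have $p_1^*\mathcal F\simeq p_2^*\mathcal F$ on the open subset of $\bar X_1$ where $p_2$ is defined. No flatness or cocycle condition is required. The vanishing property we study is:

> **(V)** For every Hecke-invariant $\mathcal F$, every real $t>0$ and every $q>0$,
> $$R^q\pi_*\bigl(\mathcal F\otimes\mathcal O(-\lceil tA\rceil)\bigr)=0.$$

For small $t$ this says $R^q\pi_*(\mathcal F\otimes\mathcal O(-D))=0$. If $\mathcal F$ is a vector bundle, then $\pi_*\mathcal F(-D)$ is $R$-flat. Hence the vanishing persists after any base change of $R$, in particular to $k$, and $\pi_*\mathcal F(-D)$ commutes with that base change.

### 1.3. Results

**Theorem A (any Shimura datum, any $p$).** *Consider a model such that $\bar X$ is smooth over $R$, $D$ is a relative normal crossings divisor, and a positive power of $\mathcal L=\Omega^d_{\bar X/R}(\log D)$ is the pull-back of an ample line bundle on $X^*$. Assume one of the following:*

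*(a) $K_\ell$ has no element of order $p$;*

*(b) all the maps $X_U\to X$ are étale.*

*Then (V) holds after a finite extension of $R$. In particular, over $R$ and over $k$,*
$$R^q\pi_*\mathcal V(-D)=0\qquad(q>0)$$
*for $\mathcal V=\mathcal O$, and for every vector bundle $\mathcal V$ obtained from $\Omega^1_{\bar X/R}(\log D)$ by a representation of $\mathrm{GL}_{d,R}$.*

Stroh's models satisfy the geometric hypotheses, after base change to $W(k)$ and Stein factorization of $\pi$. So Theorem A replaces his bound $p\ge d$ by (a) or (b).

Condition (a) holds for some $\ell$ if $K=\prod K_v$ lies in a principal congruence subgroup of level $N\geq3$ prime to $p$. Condition (b) holds for integral canonical models. I do not treat models for which both conditions fail at every $\ell$.

For a given Shimura variety with a smooth projective cone decomposition, the hypotheses hold at almost all $p$ by spreading out. The excluded primes do not depend on $\mathcal V$. This includes types $E_6$ and $E_7$. At small primes the theorem applies whenever such a model exists; we do not construct new models.

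**Theorem B (abelian type, any $p$, any level at $p$).** *Let the datum be of abelian type, and let $K=K_pK^p$ with $K_p$ arbitrary and $K^p$ neat. Let $\bar X\to X^*$ be the compactifications of [W1, MW], obtained by normalization from a quasi-parahoric level. Take the cone decomposition projective and sufficiently fine, as specified in §4.*

*Then $\bar X\to X^*$ is a model and (V) holds. In particular $R^q\pi_*\mathcal O(-D)=0$ for $q>0$. If $K_p$ is hyperspecial, the same holds for the subcanonical extensions of all the automorphic bundles of [W2].*

The novelty claimed in Theorem B is for data not of Hodge type. A higher Koecher principle for the smooth models in both theorems is deduced in §6.

Both theorems follow from a criterion. A **stratum** of $S_U^*$, or of a toroidal compactification, means an $F$-irreducible component of one of the usual strata. The closure of a stratum $Z$ in the integral model is written $\overline Z$. Consider two conditions.

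> **(H1)** The action of $G(\mathbb Q_\ell)$ on the tower $(S_U^*)$ extends to the tower $(X_U^*)$. Equivalently, for each $g$ the normalizations of $X^*$ in $S_g$ via $p_1$ and $p_2$ coincide.
>
> **(H2)** For every $U$ and every closed point $x\in X_U^*$, there is a stratum $Z(x)$ of $S_U^*$ such that, for all strata $Z$, we have $x\in\overline Z$ if and only if $Z(x)\subset\overline Z$.

**Theorem C.** *Every model satisfying (H1) and (H2) satisfies (V).*

Here are examples of Hecke-invariant sheaves, under (H1). Let $\mathcal V$ be a vector bundle whose generic fibre is the canonical extension of an automorphic bundle, and whose Hecke isomorphisms extend over the interiors $X_g$. These isomorphisms also extend over the generic points of the boundary, by functoriality of canonical extensions in characteristic zero [Ha]. By normality, $\mathcal V$ is Hecke-invariant. So are the sheaves $\mathcal V/p^n$, and their restrictions to zero schemes of Hecke-equivariant sections.

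**Credit for the method.** Combining a multiplication map, a trace and Serre vanishing is a familiar technique in toric geometry. Boxer and Pilloni [BP] use multiplication by $\ell$ on boundary charts in this way. Here we obtain such a map without charts, as a local branch of a Hecke correspondence. The main work for Theorem A is to show that (H1) and (H2) are automatic.

## 2. Contracting Hecke operators

Let $\mathcal D$ be a connected component of the Hermitian domain. Let $\mathcal D^*$ be its union with the rational boundary components $\mathcal D_P$, which we index by their parabolic normalizers $P$. Then
$$S_U^*(\mathbb C)=G(\mathbb Q)_+\backslash\,\mathcal D^*\times G(\mathbb A_f)/K^\ell U.$$
Let $W$ be the unipotent radical of $P$. We use three standard facts. The first two are in [AMRT, Ch. III].

**(F1)** There is a $\mathbb Q$-cocharacter $\mu$ of $G^{\rm der}$ whose centralizer $M$ in $G$ is a Levi subgroup of $P$, and whose weights on $\operatorname{Lie}W$ are positive. It has a single weight $e>0$ on the centre of $\operatorname{Lie}W$. The groups $W(\mathbb R)$ and $\mu(\mathbb R_{>0})$ act trivially on $\mathcal D_P$.

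**(F2)** The centre of $\operatorname{Lie}W_{\mathbb R}$ contains an open cone $\Omega_P$. On each component, a toroidal compactification is given by compatible fans in the closures $\overline{\Omega}_P$. Its normalization in a cover of higher level is given by the same fans. Boundary Cartier divisors correspond to invariant piecewise linear functions, compatibly with pull-back.

The stratum of a cone with interior in $\Omega_P$ maps onto the image of $\mathcal D_P$. Over a Zariski neighbourhood of that image, only the strata of cones in $\overline\Omega_P$ occur.

**(F3)** The decomposition of $S_U^*$ by cusp labels is defined over the reflex field [Pi, 6.3, 12.3]. In particular, if $\zeta\in\mathcal D_P$ and the points $[\zeta,h]$, $[\zeta,h']$ lie in the same stratum, then $h'\in P(\mathbb A_f)hK^\ell U$.

For $h\in G(\mathbb A_f)$ put $P_h=h_\ell^{-1}P(\mathbb Q_\ell)h_\ell$, and define $W_h,M_h$ likewise. For a sufficiently divisible integer $a>0$, the element $\gamma=\mu(\ell^a)$ lies in $h^\ell K^\ell(h^\ell)^{-1}$ away from $\ell$. We call
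$$g=h_\ell^{-1}\gamma h_\ell\in G(\mathbb Q_\ell)$$
a **contracting element** for $(P,h)$, with **multiplier** $\lambda=\ell^{ae}$. Then $g^n$ is a contracting element with multiplier $\lambda^n$.

**Lemma 1.** *Let $\zeta\in\mathcal D_P$ and let $g$ be as above.*

1. *At every level, the point $[\zeta,h]$ is unchanged when $h$ is multiplied on the right by $g$ or by an element of $W_h$.*
2. *Over a Zariski neighbourhood of $[\zeta,h]$ in $S_g^*$, the generic fibres of $\bar X_1$ and $\bar X_2$ coincide, and $p_1^*A=\lambda p_2^*A$.*
3. *Let $E\subset\bar X$ and $E'\subset\bar X_1$ be the boundary divisors defined by one ray of the fan lying in $\Omega_P$, on the component indexed by $h$. Then $p_1$ and $p_2$ both map $E'$ dominantly to $E$. Moreover $\pi p_1=\pi p_2$ on $E'$, and $\operatorname{ord}_{E'}p_1^*E=\lambda\operatorname{ord}_{E'}p_2^*E$.*

*Proof.* The assertion about $W_h$ follows from (F1) and the density of $W(\mathbb Q)$ in $W(\mathbb A_f)$. By the choice of $a$,
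$$[\tau,hg]=[\gamma^{-1}\tau,h]\qquad(\tau\in\mathcal D^*).$$
Together with (F1), this proves (1).

Let $\Sigma$ be the system of fans on the component indexed by $h$, and let $\psi$ be the function defining $A$. The formula shows that $\bar X_{1,\mathbb C}$ and $\bar X_{2,\mathbb C}$ are given on this component by $\Sigma$ and $\gamma\Sigma$. The divisors $p_1^*A$ and $p_2^*A$ are given by $\psi$ and $\psi\circ\gamma^{-1}$.

On $\overline\Omega_P$, the element $\gamma$ acts as the scalar $\lambda$. So the two fans agree there, and $\psi=\lambda\,\psi\circ\gamma^{-1}$. With (F2) and (1), this gives (2) and (3) over $\mathbb C$. They descend to $F$ because the maps involved are defined over $F$. ∎

## 3. Proof of Theorem C

By properness over $R$, it suffices to prove vanishing at each closed point $x$ of the special fibre of $X^*$. We may assume $x\notin X$.

Choose a point $x_\infty=(x_U)$ of the tower above $x$. Let $H\subset G(\mathbb Q_\ell)$ be its stabilizer, and put $I=H\cap K_\ell$. The group $H$ acts on the union of henselian local rings
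$$\mathcal O_\infty=\varinjlim_U\mathcal O^h_{X_U^*,x_U}.$$
By normality, $X_U^*=X^*_{U'}/U$ for $U'$ open and normal in $U$. The theory of decomposition groups therefore gives
$$\mathcal O_\infty^{H\cap U}=\mathcal O^h_{X_U^*,x_U}.\tag{1}$$

### Step 1. The stabilizer lies in a parabolic subgroup

Since $x\in\overline{Z(x)}$, some closed point of $Z(x)$ specializes to $x$. Lift it to a complex point $z=[\zeta,h]$ of the tower which is algebraic over $F$ and specializes to $x_\infty$. Then $\zeta\in\mathcal D_P$ for some $P$ with $\dim\mathcal D_P=\dim Z(x)$.

At every level $U$, the point $z$ lies in $Z(x_U)$. Indeed, the stratum containing $z$ has dimension $\dim Z(x)$, and its closure contains $Z(x_U)$. On the other hand, the image of $Z(x_U)$ in $S^*$ is a stratum whose closure contains $x$, so $\dim Z(x_U)\ge\dim Z(x)$.

If $b\in H$, the same argument applies to $zb=[\zeta,hb]$. By (F3), $b\in P_hU$ for every $U$. Since $P_h$ is closed,
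$$H\subset P_h.$$

### Step 2. Choice of the operator

The group $I$ is a compact $\ell$-adic Lie group, so a pro-$p$ Sylow subgroup $Q\subset I$ is finite. A finite subgroup of $P_h=W_h\rtimes M_h$ is conjugate under $W_h$ to a subgroup of $M_h$. By Lemma 1(1), replacing $h$ by $hu$ with $u\in W_h$ does not change $z$. We may therefore assume $Q\subset M_h$.

Let $g$ be a contracting element for $(P,h)$, with multiplier $\lambda$. It fixes $z$. Since $R$ is complete, $z$ has a unique specialization, so $g\in H$. Also $g$ commutes with $Q$. Put
$$U_n=K_\ell\cap g^nK_\ell g^{-n},\qquad T=\operatorname{Spec}\mathcal O_\infty^I,\qquad T_n=\operatorname{Spec}\mathcal O_\infty^{H\cap U_n}.$$
By (1), the correspondence attached to $g^n$ induces two finite maps $p_1,p_2:T_n\to T$. They have the following properties.

**(i) The degree of $p_1$ is prime to $p$.** It divides $[I:H\cap U_n]$, and $H\cap U_n$ contains $Q$.

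**(ii) For large $n$, the $T$-scheme $(T_n,p_2)$ is independent of $n$.** Translation by $g^n$ identifies it with $\operatorname{Spec}\mathcal O_\infty^{J_n}\to T$, where
$$J_n=\{b\in I: g^nbg^{-n}\in K_\ell\}.$$
Let $b\mapsto b_M$ be the projection $P_h\to M_h$. Conjugation by $g$ contracts $W_h$ in the $\ell$-adic topology. Hence $g^nbg^{-n}b_M^{-1}\to1$ uniformly for $b$ in the compact set $I\subset P_h$. Thus $J_n=\{b\in I:b_M\in K_\ell\}$ for all large $n$.

### Step 3. The two toroidal models agree near the fibre

Fix $n$, write $U=U_n$, and form $\bar X_1,\bar X_2$ for $g^n$. By (H1), both are proper and birational over $X_U^*$. Both are isomorphisms over $X_U$, which is the complement of the closure of $S_U^*\setminus S_U$.

Base change both to $\operatorname{Spec}\mathcal O_{X_U^*,x_U}$. A prime divisor on either scheme meets $X_U$ or is a boundary component. A boundary component has generic point of characteristic zero. Its image is the closure $\overline Z$ of a stratum, with $x_U\in\overline Z$. By (H2) and Step 1, $\overline Z$ contains $z$. So the generic point of the divisor lies over the neighbourhood in Lemma 1(2).

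The two schemes therefore have the same prime divisors, regarded as valuations. The divisors $p_1^*A$ and $\lambda^np_2^*A$ have the same coefficients. By normality,
$$H^0(\bar X_1,\mathcal O(-mp_1^*A))=H^0(\bar X_2,\mathcal O(-m\lambda^np_2^*A))\qquad(m\ge0)$$
over this local base. Both $-p_1^*A$ and $-p_2^*A$ are relatively ample. Taking Proj, we conclude that over a neighbourhood of $x_U$
$$\bar X_1=\bar X_2,\qquad p_1^*A=\lambda^np_2^*A.\tag{2}$$

### Step 4. The trace

Put $Y=\bar X\times_{X^*}T$ and $Y_n=\bar X_1\times_{X_U^*}T_n$. These are normal integral schemes. By (2) there are finite maps $p_1,p_2:Y_n\to Y$, and $p_1^*\mathcal F\simeq p_2^*\mathcal F$.

By (ii), the $Y$-scheme $(Y_n,p_2)$ is the normalization of $Y$ in a field independent of large $n$. Serre vanishing gives an integer $m_0$, **independent of $n$**, such that
$$H^q\bigl(Y_n,p_2^*(\mathcal F(-mA))\bigr)=0\qquad(q>0,\ m\ge m_0).\tag{3}$$

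Given $t>0$, put $m=\lfloor t\lambda^n\rfloor$ and $s=m/\lambda^n$. For large $n$ we have $m\ge m_0$ and $\lceil sA\rceil=\lceil tA\rceil$. By (2), $mp_2^*A=s\,p_1^*A$. Inclusion and the field trace give maps
$$\mathcal O_Y(-\lceil sA\rceil)\longrightarrow p_{1*}\mathcal O_{Y_n}(-s\,p_1^*A)\xrightarrow{\ \rm Tr\ }\mathcal O_Y(-\lceil sA\rceil).$$
To see that the trace has this target, let $v$ be the valuation of a prime divisor of $Y$. If a function has value at least $s\,v(A)$ at every extension of $v$, so does the sum of its conjugates.

The composite is multiplication by $\deg p_1$, which is a unit by (i). Tensor with $\mathcal F$ and use the projection formula, which holds for all quasi-coherent sheaves because $p_1$ is affine. We find that $\mathcal F\otimes\mathcal O_Y(-\lceil tA\rceil)$ is a direct summand of
$$p_{1*}\bigl(p_1^*\mathcal F\otimes p_2^*\mathcal O(-mA)\bigr)\simeq p_{1*}p_2^*(\mathcal F(-mA)).$$
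By (3), its higher cohomology vanishes. Since $T$ is the henselization of $X^*$ at $x$, this proves Theorem C. ∎

## 4. Proof of Theorem B

We first give a test for (H2). Let $\pi'$ be a proper morphism to $X_U^*$ from a flat integral model of a toroidal compactification of $S_U$. Suppose that each point $y$ of the source has a **smallest toroidal stratum** $Y(y)$. This means that, for toroidal strata $Y$, we have $y\in\overline Y$ if and only if $Y(y)\subset\overline Y$. Put $Z(y)=\pi'(Y(y))$, a stratum of $S_U^*$.

**Lemma 2.** *If $y\mapsto Z(y)$ is constant on each closed fibre of $\pi'$, then (H2) holds at level $U$.*

*Proof.* Let $Z(x)$ be its value on the fibre over $x$. Then $x\in\overline{Z(x)}$. Conversely, suppose $x\in\overline Z$, and choose a toroidal stratum $Y$ mapping onto $Z$. By properness, some $y\in\overline Y$ lies over $x$. Then $Y(y)\subset\overline Y$, so $Z(x)\subset\overline Z$. ∎

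Now take $R$ to be the completed strict henselization of the local ring of the reflex field at a place above $p$. Choose $\ell\ne p$ with $K=K^\ell K_\ell$. We use the following results from [W1, Theorems A and B and their construction]; see also [MW, Introduction and Theorem D], and [Ma] for Hodge type.

1. The compactifications are normal, proper and flat. The minimal ones form a tower with finite transition maps and an action of $G(\mathbb A_f^p)$.
2. Both compactifications are stratified by normal flat subschemes extending the usual strata. The map $\pi$ sends strata onto strata and is the identity on the interior. Étale locally, the toroidal stratification is that of a torus embedding over a normal flat base.
3. After a finite base extension, the components of both compactifications are compatibly finite quotients of Hodge-type compactifications. The Hodge-type compactifications are normalizations of Siegel ones, followed in the toroidal case by a subdivision of fans.

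"Sufficiently fine" means that the fans on these finitely many Hodge-type varieties refine the pull-backs of projective Siegel fans. This can always be achieved by refinement.

**The divisor $A$.** It exists in the Siegel case for projective fans [FC, V.5.8]. Its existence passes to finite covers by pull-back. It passes to a projective subdivision by adding the divisor of a polarization function to a large multiple of the pull-back. It passes to finite normal quotients by taking norms, which preserve ampleness [EGA II, 6.6]. So (3) shows that $\bar X\to X^*$ is a model.

**The hypotheses.** Condition (H1) follows from (1). By the local description in (2), $Y(y)$ exists: it is the generic fibre of the connected component of the integral stratum through $y$. The integral minimal strata are normal and flat. Hence $Z(y)$ is the generic fibre of the connected component of the integral stratum through $\pi(y)$. It depends only on $\pi(y)$, so Lemma 2 gives (H2) at every level.

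Theorem C now gives (V). The bundles of [W2] extend prime-to-$p$ Hecke-equivariant bundles on $X$ and are canonical extensions on the generic fibre. So they are Hecke-invariant by §1.3. ∎

## 5. Proof of Theorem A

We verify (H1) and (H2) after a finite extension of $R$. Such an extension preserves the hypotheses: $\bar X$ remains smooth and $\pi_*\mathcal O=\mathcal O$ persists, so $X^*$ remains normal.

### 5.1. Preliminaries

Blowing up a smooth closed boundary stratum gives another model with the same $X^*$ and the same hypotheses. Indeed, $\mathcal L$ pulls back to the new log canonical bundle, and we may replace $A$ by a large multiple of its pull-back plus the exceptional divisor. Conditions (H1) and (H2) concern only $X^*$. After barycentric subdivision we may thus assume that $D$ has strict normal crossings.

Let $X'\to X$ be finite étale, and let $\bar X'$ be the normalization of $\bar X$ in it. Let $y\in\bar X$ be a closed point, and let $t_1,\dots,t_r$ be equations for the components of $D$ through $y$. By the relative Abhyankar lemma [SGA1, XIII.5.5], each henselian local ring of $\bar X'$ above $y$ has the form
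$$\mathcal O^h_{\bar X,y}[t_1^{1/N},\dots,t_r^{1/N}]^\Theta,\qquad p\nmid N,\quad\Theta\subset\mu_N^r.\tag{4}$$
Taking $\Theta$-invariants is exact. Hence the special fibre of $\bar X'$ is normal. Likewise, the reduced preimage of any intersection of components of $D$ is normal and flat over $R$.

### 5.2. Reduction to case (b)

**Lemma 3.** *In case (a), condition (b) holds after a finite extension of $R$.*

*Proof.* The tower $(S_U)$ is a pro-étale torsor over $S$ under the quotient of $K_\ell$ by a central subgroup. By (a), this group has pro-order prime to $p$.

By the reciprocity law for connected components [De, 2.6], $\operatorname{Gal}(\bar F/F)$ acts on geometric components through local units at $p$. These act through a continuous map to an abelian quotient of $G(\mathbb Q_p)$. An open subgroup therefore acts through $K^\ell\cap G(\mathbb Q_p)$, hence trivially. So after a finite extension, all geometric components of all the $S_U$ are defined over $F$.

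Fix a connected component $X^0$ of $X$. The monodromy group $\Delta$ of the tower over $X_F^0$ now equals its geometric monodromy group. This is the closure of the image of an arithmetic group $\Gamma$. Up to finite index, $\Gamma$ is the product of $\Gamma\cap G^{\rm der}$ and a central subgroup which acts trivially. Thus $\Delta\to G^{\rm ad}(\mathbb Q_\ell)$ has finite kernel. Its image is Zariski dense by Borel's density theorem. So the centre of $\Delta$ is finite.

We claim that inertia along $X_k^0$ is central in $\Delta$. Take a finite quotient of $\Delta$, of order $N$, and let $V\to X_F^0$ be the corresponding geometrically connected cover. Adjoin to $R$ an $N$-th root of a uniformizer. By Abhyankar's lemma and purity, the cover then extends to an étale cover of $X^0$. The special fibre of its compactification is normal by (4) and connected by Zariski's theorem, so it is irreducible.

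The valuation of $X_k^0$ therefore has only one extension to the function field of $V$. Its decomposition group is the whole Galois group. Tame inertia is central in the decomposition group, because $k$ contains all roots of unity of order prime to $p$. This proves the claim.

The inertia subgroup of $\Delta$ is thus finite, of order prime to $p$. One finite extension of $R$ kills it, and purity gives (b). ∎

From now on we assume (b), so (4) applies to all the $\bar X_U$.

### 5.3. Condition (H1)

Fix $g$. We claim that, inside the space of pluricanonical forms on $S_g$,
$$H^0(\bar X_1,p_1^*\mathcal L^m)=H^0(\bar X_2,p_2^*\mathcal L^m)\qquad(m\ge0).$$
By symmetry and normality, it suffices to show that a section on $\bar X_2$ is regular along each prime divisor of $\bar X_1$. For horizontal divisors this holds because logarithmic pluricanonical forms do not depend on the toroidal compactification.

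Let $\xi$ be a generic point of the special fibre of $\bar X_1$. By (b), $\bar X_1$ is smooth over $R$ at $\xi$, so a uniformizer $\varpi$ of $R$ is a uniformizer of $\mathcal O_\xi$. Properness gives maps $\operatorname{Spec}\mathcal O_\xi\to\bar X_2\to\bar X$. Near the image, $\mathcal L$ has a generator
$$d\log t_1\wedge\dots\wedge d\log t_r\wedge dt_{r+1}\wedge\dots\wedge dt_d.$$
Each $t_i$ pulls back to $\varpi^{a_i}u_i$ with $u_i$ a unit. So $d\log t_i$ pulls back to the regular relative form $d\log u_i$. This proves the claim.

By the hypothesis on $\mathcal L$, the Proj of these two graded rings are the two normalizations of $X^*$. This is (H1). In particular, $p_1$ and $p_2$ are both finite étale maps $X_g\to X$.

### 5.4. Extending $p_2$ along the boundary

**Lemma 4.** *Let $w\in\bar X_1$ be a closed point such that $p_1(w)$ lies on exactly one component of $D$. Then $p_2:\bar X_1\dashrightarrow\bar X$ is defined at $w$.*

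*Proof.* The tower defines a $G^{\rm ad}(\mathbb Q_\ell)$-local system $\mathbb L$ on $X$, and translation by $g$ gives $p_1^*\mathbb L\simeq p_2^*\mathbb L$.

At a point $y$ as in (4), the local monodromy of $\mathbb L$ factors through $\prod_{\ell'\ne p}\mathbb Z_{\ell'}(1)^r$. It can be computed at a characteristic zero point of the stratum through $y$. There it is generated by $\exp N_1,\dots,\exp N_r$, where the $N_i$ are the linearly independent generators of a cone. So it factors faithfully through $\mathbb Z_\ell(1)^r$. Thus the local splitting field of $\mathbb L$ is obtained by adjoining exactly the $\ell$-power roots of $t_1,\dots,t_r$.

Let $\tilde X$ be the normalization of the closure of $X_g$ in $\bar X_1\times_{X_g^*}\bar X_2$. Let $\beta:\tilde X\to\bar X_1$ be the projection and $\tilde p_2:\tilde X\to\bar X$ the map induced by $p_2$. The fibre $\Phi=\beta^{-1}(w)$ is connected. It maps finitely to a fibre of $\bar X_2\to X_g^*$, so $-\tilde p_2^*A$ is ample on $\Phi$.

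Let $t$ be the pull-back of an equation of $D$ at $p_1(w)$. Let $u\in\Phi$ be a closed point and put $L=\operatorname{Frac}\mathcal O^h_{\tilde X,u}$. Let $s$ be the pull-back of an equation of a component of $D$ at $\tilde p_2(u)$. Comparing the splitting fields of the two pull-backs of $\mathbb L$ gives
$$L(s^{1/\ell^\infty})\subset L(t^{1/\ell^\infty}).$$
By Kummer theory, for every $n$ there are $n'\ge n$ and $j\in\mathbb Z$ with $s^{\ell^{n'-n}}\in t^j(L^\times)^{\ell^{n'}}$.

Take divisors in the normal noetherian ring $\mathcal O^h_{\tilde X,u}$. In the exterior square of its free divisor group, the element $\operatorname{div}s\wedge\operatorname{div}t$ is then divisible by $\ell^n$ for every $n$, so it is zero. Since $\operatorname{div}t\neq0$, the divisor of $s$ is a rational multiple of that of $t$.

Hence $\tilde p_2^*A=c(u)\operatorname{div}t$ near $u$, for some $c(u)\in\mathbb Q$. As $t$ vanishes on $\Phi$, the number $c(u)$ is unique and locally constant on $\Phi$. It is therefore constant. So a multiple of $\tilde p_2^*A$ is principal near $\Phi$. By ampleness $\Phi$ is finite, and Zariski's main theorem shows that $\beta$ is an isomorphism near $w$. ∎

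### 5.5. Condition (H2)

By (4), every point $y\in\bar X_U$ has a smallest toroidal stratum. So $Z(y)$ is defined as in §4. Put $\delta(y)=\dim Z(y)$. This function is compatible with change of level and with blowing up strata.

**Proposition 5.** *The function $\delta$ is constant on every complete irreducible curve $C\subset\bar X_k$ contracted by $\pi$.*

*Proof.* The curve lies in $D$. If it lies in several components, blow up the smallest closed stratum containing it. Then replace $C$ by a curve above it meeting the open stratum of the exceptional divisor. We may thus assume that $C$ is contained in exactly one component $E$ of $D$.

Let $\rho\subset\Omega_P$ be a ray defining $E$, on the component indexed by $h$. Let $Z$ be the stratum of $S^*$ dominated by $E_F$. Let $B\subset E$ be the reduced closure of $E_F\setminus\pi^{-1}(Z)$. It is a union of closed strata, and $\delta=\dim Z$ on $E\setminus B$.

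A cone containing $\rho$ gives a stratum over $Z$ exactly when all its rays lie in $\overline\Omega_P$. So $B$ is a union of components of the intersections of $E$ with other components of $D$. In particular $B$ is a Cartier divisor on $E$, flat over $R$, and $C\not\subset B$. We must show that $C\cap B=\emptyset$.

*Constants.* Let $a_E$ be the multiplicity of $E$ in $A$. Let $\mathcal I_B$ be the ideal of $B$ in $\bar X$. Choose $m>0$ such that $\mathcal O(-mA)$ and $\mathcal I_B(-mA)$ are $\pi$-generated. Let $\mathcal J$ be the ideal of $\overline Z_F\setminus Z$ in $S^*$, and choose an integer $c>0$ with
$$\mathcal O_{E_F}(-cB)\subset\mathcal J\mathcal O_{E_F}\subset\mathcal O_{E_F}(-B).\tag{5}$$

Now let $g$ be any contracting element for $(P,h)$, with multiplier $\lambda$. We will prove
$$\lambda\,(B\cdot C)\le-c\,m\,a_E\,(E\cdot C).\tag{6}$$
The right side is independent of $g$, and $\lambda$ can be arbitrarily large. So (6) forces $B\cdot C\le0$. Since $C\not\subset B$, this gives $C\cap B=\emptyset$.

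*Leading terms.* Let $E'\subset\bar X_1$ be as in Lemma 1(3). By (4), $E'$ is normal and meets no other component of $p_1^{-1}(E)$. By (H1), $\pi p_2$ is a morphism on all of $\bar X_1$, and it agrees with $\pi p_1$ on $E'$. Put $x=\pi(C)$, and replace $E'$ by its base change to $\operatorname{Spec}\mathcal O_{X^*,x}$.

Let $\mathfrak a=(\pi_*\mathcal O(-mA))_x\subset\mathcal O_{X^*,x}$. For $f\in\mathfrak a$, the function $(f\circ\pi p_2)^\lambda$ is regular along $E'$. By Lemma 1(3), it vanishes along $E'$ to order at least $ma_E\operatorname{ord}_{E'}p_1^*E$. It therefore restricts to a regular section
$$\theta(f)\in H^0\bigl(E',\,p_1^*\mathcal O(-ma_EE)|_{E'}\bigr).$$

*A section which is nonzero on a lift of $C$.* Choose an irreducible curve $C'\subset E'$ above $C$. Choose a closed point $w\in C'$ such that $p_1(w)$ lies on no component of $D$ except $E$. By Lemma 4, $p_2$ is defined at $w$.

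Near $w$ the boundary of $\bar X_1$ is $E'$, and $p_2$ maps $E'$ dominantly to $E$. The pull-back under $p_2$ of any other component of $D$ is then a divisor supported in $E'$ but not containing $E'$. So it is empty near $w$. In particular $p_2(w)\notin B$.

Choose $f\in(\pi_*\mathcal I_B(-mA))_x$ generating $\mathcal O(-mA)$ at $p_2(w)$. Near $w$, the divisor of $(f\circ\pi p_2)^\lambda$ is $\lambda ma_E\,p_2^*E=ma_E\,p_1^*E$. Hence $\theta(f)(w)\ne0$.

*Its order of vanishing above $B$.* Let $b$ be a generic point of the divisor $p_1^*B$ on $E'$. It has characteristic zero. Since $E'$ is normal and $E$ is proper, the rational map $\nu=p_2|_{E'}:E'\dashrightarrow E$ is defined at $b$.

Choose $f_1\in\mathfrak a$ generating $\mathcal O(-mA)$ at $\nu(b)$. Then $f/f_1$ lies in $\mathcal I_B$ at $\nu(b)$, and
$$\theta(f)=\nu^*\bigl((f/f_1)|_E\bigr)^\lambda\,\theta(f_1).$$
Using the regularity of $\theta(f_1)$, then (5) and $\pi\nu=\pi p_1$, we get
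$$c\operatorname{ord}_b\theta(f)\ \ge\ c\lambda\operatorname{ord}_b\nu^*B\ \ge\ \lambda\operatorname{ord}_b(\mathcal J\mathcal O_{E',b})\ \ge\ \lambda\operatorname{ord}_bp_1^*B.$$

So $c\operatorname{div}\theta(f)-\lambda p_1^*B$ is an effective Cartier divisor on $E'$ which does not contain $w$. Its degree on the complete curve $C'$ is nonnegative. Dividing by the degree of $C'\to C$ gives (6). ∎

The closed fibres of $\pi$ are connected and projective, so Proposition 5 shows that $\delta$ is constant on each of them. It is then constant on the closed fibres of $\bar X_U\to X_U^*$ for every $U$.

If $y$ specializes to $y'$ within such a fibre, then $Z(y')\subset\overline{Z(y)}$. These strata have the same dimension, so they are equal. By connectedness, $Z(y)$ is constant on the fibre. Lemma 2 gives (H2), and Theorem C gives (V).

Finally, $\Omega^1_{\bar X/R}(\log D)$ is a canonical extension on the generic fibre [Mu]. Its Hecke isomorphisms extend over $X_g$ because $p_1$ and $p_2$ are étale there. So it and all its associated bundles are Hecke-invariant. Their vanishing descends to the original ring $R$ by faithful flatness. This proves Theorem A. ∎

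## 6. The higher Koecher principle

The deduction of the next statement from relative vanishing by duality is due to Lan [L1], who proved it in PEL type.

**Corollary 6.** *Take a model as in Theorem A, with $R$ enlarged as there, or as in Theorem B with hyperspecial level and a smooth cone decomposition. Let $\mathcal V$ be a Hecke-invariant vector bundle, and let $c$ be the codimension of $S^*\setminus S$ in $S^*$. For $R_0=R$ or $R/\varpi^n$, the restriction map*
$$H^i(\bar X_{R_0},\mathcal V)\longrightarrow H^i(X_{R_0},\mathcal V)$$
*is bijective for $i<c-1$ and injective for $i=c-1$.*

*Proof.* In both cases $\bar X$ is smooth and the Hecke maps are étale on the interior. So $\mathcal V^\vee\otimes\mathcal L$ is Hecke-invariant. Work over $R_0$ and put $N=\dim\bar X_{R_0}$. By (V), the complex $R\pi_*(\mathcal V^\vee\otimes\mathcal L(-D))$ is a single sheaf $\mathcal G$. Since $R_0$ is Gorenstein, Grothendieck duality gives
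$$R\pi_*\mathcal V\,[N]\simeq\mathcal Hom(\mathcal G,\mathcal K^\bullet),$$
where $\mathcal K^\bullet$ is the residual complex of $X^*_{R_0}$.

The term $\mathcal K^{-j}$ is a sum of injective hulls of points whose closures have dimension $j$. The boundary of $X^*_{R_0}$ has dimension $N-c$. So $\mathcal Hom(\mathcal G,\mathcal K^{-j})$ is flasque, and for $j>N-c$ it has no nonzero sections supported on the boundary. Hence $H^i_D(\bar X_{R_0},\mathcal V)=0$ for $i<c$. The long exact sequence of local cohomology finishes the proof. ∎

## References

[AIP] F. Andreatta, A. Iovita, V. Pilloni, *$p$-adic families of Siegel modular cuspforms*, Ann. of Math. 181 (2015).

[AMRT] A. Ash, D. Mumford, M. Rapoport, Y.-S. Tai, *Smooth compactifications of locally symmetric varieties*, 2nd ed., Cambridge, 2010.

[BP] G. Boxer, V. Pilloni, *Higher Coleman theory*, arXiv:2110.10251.

[De] P. Deligne, *Variétés de Shimura: interprétation modulaire, et techniques de construction de modèles canoniques*, Proc. Sympos. Pure Math. 33, part 2 (1979).

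[EGA II] A. Grothendieck, J. Dieudonné, *Éléments de géométrie algébrique II*, Publ. Math. IHÉS 8 (1961).

[FC] G. Faltings, C.-L. Chai, *Degeneration of abelian varieties*, Springer, 1990.

[GK] W. Goldring, J.-S. Koskivirta, *Strata Hasse invariants, Hecke algebras and Galois representations*, Invent. Math. 217 (2019).

[Ha] M. Harris, *Functorial properties of toroidal compactifications of locally symmetric varieties*, Proc. London Math. Soc. 59 (1989).

[L1] K.-W. Lan, *Higher Koecher's principle*, Math. Res. Lett. 23 (2016).

[L2] K.-W. Lan, *Integral models of toroidal compactifications with projective cone decompositions*, Int. Math. Res. Not. (2017).

[LS1] K.-W. Lan, B. Stroh, *Relative cohomology of cuspidal forms on PEL-type Shimura varieties*, Algebra Number Theory 8 (2014).

[LS2] K.-W. Lan, B. Stroh, *Compactifications of subschemes of integral models of Shimura varieties*, Forum Math. Sigma 6 (2018), e18.

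[Ma] K. Madapusi Pera, *Toroidal compactifications of integral models of Shimura varieties of Hodge type*, Ann. Sci. Éc. Norm. Supér. 52 (2019).

[Mu] D. Mumford, *Hirzebruch's proportionality theorem in the non-compact case*, Invent. Math. 42 (1977).

[MW] S. Mao, P. Wu, *Canonical extensions of $p$-adic shtukas on toroidal compactifications of Shimura varieties*, arXiv:2605.30086.

[Pi] R. Pink, *Arithmetical compactification of mixed Shimura varieties*, Bonner Math. Schriften 209 (1990).

[SGA1] A. Grothendieck et al., *Revêtements étales et groupe fondamental*, Lecture Notes in Math. 224.

[St] B. Stroh, *Cohomologie relative des formes cuspidales*, arXiv preprint, 2013.

[W1] P. Wu, *Arithmetic compactifications of integral models of Shimura varieties of abelian type*, arXiv:2505.09135.

[W2] P. Wu, *Principal bundles on toroidal compactifications of integral canonical models of abelian-type Shimura varieties*, arXiv:2601.07720.
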